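\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}

\newcommand{\Z}{{\mathbf{Z}}}
\newcommand{\Q}{{\mathbf{Q}}}
\newcommand{\C}{{\mathbf{C}}}
\newcommand{\F}{{\mathbf{F}}}
\newcommand{\PP}{{\mathbf{P}}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\ur}{\mathrm{ur}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Absolutely simple abelian schemes]{Absolutely simple abelian schemes of unbounded dimension over a ring of integers}
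\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A number field $K$ and a finite set $S$ of its primes form a {\it Schoof pair} if only finitely many absolutely simple semistable abelian varieties over $K$ have good reduction outside $S$. It has been asked whether every pair is a Schoof pair. We show that the answer is negative, even for $S=\emptyset$: there are absolutely simple abelian varieties of unbounded dimension with good reduction everywhere over one number field.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Abelian varieties with good reduction everywhere}
By the theorems of Faltings and Zarhin \cite{Fa,Za}, a number field $K$ carries only finitely many abelian varieties of a given dimension with good reduction outside a given finite set $S$. Over small fields, and for semistable varieties, one can say much more, with no restriction on the dimension. Fontaine and Abrashkin \cite{Fo,Ab} proved that no non-zero abelian variety over $\Q$ has good reduction everywhere. Schoof obtained the same conclusion for a number of cyclotomic fields \cite{Sc1}, and showed that a semistable abelian variety over $\Q$ with good reduction outside $11$ is isogenous to a power of $J_0(11)$ \cite{Sc2}. Assuming GRH, Brumer and Kramer \cite{BK} have recently found more than $26000$ fields with no non-zero everywhere good abelian variety.

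In each of these cases the dimensions of the simple varieties are bounded. The proofs depend on discriminant bounds, which say nothing once $K$ or $S$ is large, and it has been unclear whether the conclusion fails together with the method. Brumer and Kramer call $(K,S)$ a {\it Schoof pair} if there are only finitely many absolutely simple semistable abelian varieties over $K$ with good reduction outside $S$. In \cite[Question 2]{BK} they ask whether all pairs might be Schoof pairs, a question that they trace to Khare. The word ``absolutely'' matters here. It discards the varieties obtained from a fixed one by restriction of scalars along an infinite class field tower.

We answer the question in the negative, with $S$ empty.

\begin{theorem}\label{thm:intro}
There are a number field $K$ and absolutely simple abelian varieties $A_1,A_2,\ldots$ over $\Q$, with $\dim A_i\to\infty$, all of which have good reduction at every prime of $K$.
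\end{theorem}

\noindent The $A_i$ are factors of Prym varieties. Theorem \ref{thm:Main} describes these Prym varieties and their endomorphisms.

\subsection{Notation}
Curves are smooth, projective and geometrically connected unless we say otherwise, and an affine equation stands for the corresponding smooth projective curve. For an abelian variety $A$ over a number field we write $\End^0(A)=\End(A_{\Qbar})\otimes\Q$. The Frattini subgroup of a profinite group $H$ is $\Phi(H)$. Generators of profinite groups are topological generators, and their rational representations are assumed to have open kernel.

We fix a power $r$ of $2$ so large that the number $s$ of primes $p\le 9r$ satisfies
\begin{equation}\label{eqn:r}
20s<r,
\end{equation}
which is possible because $s=O(r/\log r)$. We also fix a prime $N>2r+2$; in particular $N\ge 7$. Put
$$B=\{1,2,\ldots,r\}\cup\{8r+1,8r+2,\ldots,9r\},\qquad B_0=B\cup\{0\}.$$
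For $t\notin B_0$ let $Y_t$ be the curve
$$y^N=(x-t)\prod_{b\in B_0}(x-b).$$
It is a cover of the $x$-line $\PP^1$, totally ramified over $B_0\cup\{t,\infty\}$ and unramified elsewhere. Over a field containing $\zeta_N$ it is Galois with group $\mu_N$.

\subsection{The main theorem}
\begin{definition}
In this paper a {\it Golod--Shafarevich group} is a pro-$2$ group with a presentation on $d$ generators and fewer than $d^2/4$ relators, all lying in the Frattini subgroup of the free pro-$2$ group.
\end{definition}
\noindent Such a group is infinite, by the Golod--Shafarevich theorem (see \cite[Section 2]{Er}).

\begin{definition}
Let $G$ be a finite $2$-group and $X_G\to\PP^1$ a Galois cover of curves over $\Q$ with group $G$. We denote by $Z_{G,t}$ the normalization of $X_G\times_{\PP^1}Y_t$, which is geometrically connected since $|G|$ is prime to $N$. The {\it Prym variety} $P_{G,t}$ is the identity component of the kernel of the norm map $\Jac(Z_{G,t})\to\Jac(X_G)$.
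\end{definition}
\noindent For $t\in\Q$ the variety $P_{G,t}$ and the action of $G$ on it are defined over $\Q$. The action of $\mu_N$ is defined over $\Q(\zeta_N)$, and the sum of the elements of $\mu_N$ acts as zero. This gives a homomorphism $\Q[G]\otimes\Q(\zeta_N)\to\End^0(P_{G,t})$.

\begin{theorem}\label{thm:Main}
There exist a Golod--Shafarevich group $\Delta$, a finite quotient $G_0$ of $\Delta$, Galois covers $X_G\to\PP^1$ over $\Q$ for all finite quotients $G$ of $\Delta$ that dominate $G_0$, and a number $t\in\Q\setminus B_0$, with the following properties. Let $K$ be any number field over which $\Jac(Z_{G_0,t})$ is semistable. Then for every $G$:
\begin{enumerate}
\item \label{itm:good} $P_{G,t}$ has good reduction at every prime of $K$;
\item \label{itm:end} $\End^0(P_{G,t})=\Q[G]\otimes\Q(\zeta_N)$, and $H_1(P_{G,t}(\C),\Q)$ is free of rank $2r+1$ over this algebra.
\end{enumerate}
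\end{theorem}

Fields $K$ as in the theorem exist by the semistable reduction theorem. The first item of the next corollary therefore proves Theorem \ref{thm:intro}.

\begin{corollary}\label{cor:main}
Let $K$ be as in Theorem \ref{thm:Main}.
\begin{enumerate}
\item \label{itm:simple} There are absolutely simple abelian varieties over $\Q$ of arbitrarily large dimension with good reduction everywhere over $K$. Hence no pair $(L,S)$ with $L\supset K$ is a Schoof pair.
\item \label{itm:real} The field $K$ can be chosen totally real.
\item \label{itm:count} Suppose that $\zeta_N\in K$. There is $\alpha>0$ such that, for infinitely many $g$, the absolutely simple abelian varieties over $K$ of dimension at most $g$ with good reduction everywhere fall into at least $\exp(g^{\alpha})$ isogeny classes over $\Qbar$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $R$ be an irreducible rational representation of $\Delta$, factoring through $G$. Let $e$ be a primitive idempotent in the corresponding simple factor of $\Q[G]$, and let $A_R\subset P_{G,t}$ be the image of a non-zero integral multiple of $e$. It is defined over $\Q$ and has good reduction everywhere over $K$. By Theorem \ref{thm:Main}(\ref{itm:end}),
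$$\dim A_R=\tfrac12(2r+1)(N-1)\dim R,\qquad \End^0(A_R)=e\Q[G]e\otimes\Q(\zeta_N).$$
If $\End_\Delta(R)$ is commutative then $e\Q[G]e$ is a subfield of a cyclotomic field of $2$-power conductor. In that case $\End^0(A_R)$ is a field, and $A_R$ is absolutely simple. By Lemma \ref{lem:reps}(\ref{itm:comm}) below there are such $R$ of arbitrarily large dimension. This proves (\ref{itm:simple}).

For each of the finitely many primes $p$ of bad reduction of $\Jac(Z_{G_0,t})$ choose a finite extension $F_p/\Q_p$ over which it becomes semistable. After enlarging these fields we may assume that they all have the same degree. Krasner's lemma and weak approximation give a totally real field $K$ of that degree with $K\otimes\Q_p\cong F_p$ for these $p$. This proves (\ref{itm:real}).

If $\zeta_N\in K$ then all endomorphisms of $P_{G,t}$ are defined over $K$. So every $A_R$ has an absolutely simple factor defined over $K$. Non-isomorphic representations of $G$ belong to different simple factors of $\Q[G]$, so by Theorem \ref{thm:Main}(\ref{itm:end}) there are no non-zero homomorphisms between the corresponding varieties over $\Qbar$. Now (\ref{itm:count}) follows from Lemma \ref{lem:reps}(\ref{itm:many}).
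\end{proof}

\subsection{Golod--Shafarevich towers of curves}
The closest earlier work is that of Chenal \cite{Ch} and of Keller and Pagano \cite{KP}; see also Steklov \cite{St}. They use the Golod--Shafarevich inequality to construct regular proper arithmetic surfaces over $\Z$ with a section and with infinite \'etale fundamental group. The tower $(X_G)$ is of the same kind, and we claim no novelty for applying the inequality to the fundamental group of a curve over $\Q$. We construct the tower in full in Section \ref{sec:tower} because we need to know its shape at every prime. At the prime $2$ we use Harbater's patching \cite{Ha}, with branch points in close pairs as in Pop's half Riemann existence theorem \cite{Po}.

A tower alone leaves two difficulties. First, the Jacobians of the $X_G$ have toric reduction at some primes, and no extension of the ground field removes it. We deal with this in Section \ref{sec:good} by passing to $P_{G,t}$. Since $N$ exceeds the number of finite branch points, the cover $Y_t$ is totally ramified along every annulus that separates them, and this forces the toric part of $P_{G,t}$ to vanish. For $Y_t$ itself the phenomenon is familiar from the compact ball quotients of Deligne and Mostow \cite{DMo}; at the prime $N$ compare Raynaud \cite{Ra}.

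Second, the absolutely simple factors of the varieties in a tower might have bounded dimension, or might be defined only over larger and larger fields. We exclude both possibilities in Section \ref{sec:end} by computing all the endomorphisms. As $t$ varies, the cohomology of $P_{G,t}$ is a sum of middle convolutions in the sense of Katz \cite{Ka}, given by matrices of the type studied by Dettweiler and Reiter \cite{DR}. We show that these stay irreducible and distinct on every subgroup of finite index. Serre's Frattini argument \cite[Section 10.6]{Se1} then provides one value of $t$ that works for all $G$ at once.

\section{Preliminary results}

\subsection{Analytic curves}\label{sec:facts}
For a curve $C$ over a subfield of $\C_p$ we denote by $C^{\an}$ the Berkovich analytification of $C_{\C_p}$. A cover is {\it trivial} over a subspace $O$ if the preimage of $O$ is a disjoint union of copies of $O$. We will use the following standard facts.

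\begin{enumerate}
\item[(a)] Semistable models of $C_{\C_p}$ correspond to {\it semistable vertex sets}. These are the finite sets of type $2$ points whose complement in $C^{\an}$ is a disjoint union of open discs and finitely many open annuli. The components of the complement correspond to the closed points of the special fibre. Every finite set of type $2$ points lies in a semistable vertex set. See \cite{BPR}.
\item[(b)] The space $C^{\an}$ retracts by deformation onto an embedded copy of the dual graph of any semistable reduction \cite[Chapter 4]{Be1}. The character group of the toric part of the semistable reduction of $\Jac(C)$ is $H_1(C^{\an},\Z)$, compatibly with automorphisms \cite[Section 9.2]{BLR}.
\item[(c)] A connected \'etale Galois cover of degree prime to $p$ of an open disc is trivial. Such a cover of an open annulus, or of a once punctured open disc, is cyclic \cite[Section 6.3]{Be2}. In the last case its group is therefore the inertia group at the puncture.
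\end{enumerate}

\subsection{A criterion for semistability}
\begin{definition}
A cover $C'\to C$ is {\it almost trivial at $p$} if there is a finite set $V\subset C^{\an}$ of type $2$ points such that the cover is trivial over every connected component of $C^{\an}\setminus V$.
\end{definition}
\noindent One may always enlarge $V$. The property is preserved by pullback along a finite morphism of curves.

\begin{lemma}\label{lem:semistable}
Let $F$ be a finite extension of $\Q_p$, and let $f:C'\to C$ be an \'etale Galois cover of curves of genus at least $2$ over $F$. Assume that $f$ is almost trivial at $p$ and that $C'(F)\ne\emptyset$. If $\Jac(C)$ is semistable over $F$ then so is $\Jac(C')$.
\end{lemma}

\begin{proof}
By \cite[Theorem 2.4]{DMu}, $C$ has a stable model $\mathcal C$ over the integers of $F$. Enlarge $V$ to a semistable vertex set containing the vertex set of $\mathcal C$, and let $\mathcal C_V$ be the associated model. Then $f^{-1}(V)$ is a semistable vertex set of $C'$, and the Galois group of $f$ permutes the components of its complement freely. By (a) this group acts freely on the associated model of $C'$, with quotient $\mathcal C_V$. Thus $f_{\C_p}$ extends to a finite \'etale cover of $\mathcal C_V$.

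On geometric special fibres, the map $\mathcal C_V\to\mathcal C$ contracts trees of projective lines. It therefore induces an equivalence between the categories of finite \'etale covers of these fibres. Moreover, for a proper scheme over a henselian local ring, finite \'etale covers of the special fibre lift uniquely. We obtain a finite \'etale cover $\mathcal C''$ of $\mathcal C$ over the integers of $F^{\ur}$ whose generic fibre $C''$ is isomorphic to $C'$ over $\C_p$, as a cover of $C$.

Let $o'\in C'(F)$. The point $f(o')$ extends to a section of $\mathcal C$, so all points of $C''$ above it are rational over $F^{\ur}$. The isomorphism $C'\to C''$ is determined by the image of $o'$, and is consequently defined over $F^{\ur}$. Hence $\mathcal C''$ is a semistable model of $C'$ over $F^{\ur}$. Semistability of $\Jac(C')$ depends only on the action of inertia on a Tate module, so it holds over $F$.
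\end{proof}

\subsection{Cyclic covers with few branch points}
The next lemma holds for every prime $p$, including $p=N$.

\begin{lemma}\label{lem:tree}
Let $c_1,\ldots,c_n\in\C_p$ be distinct, with $2\le n<N$. Let $Y$ be the curve $y^N=h(x)=\prod(x-c_j)$, and let $T\subset(\PP^1)^{\an}$ be the convex hull of $\{c_1,\ldots,c_n,\infty\}$. Then every point of $T$ has exactly one preimage in $Y^{\an}$, and $Y^{\an}$ contains no embedded circle.
\end{lemma}

\begin{proof}
A type $3$ point $\xi\in T$ corresponds to a closed disc of radius $\varrho\notin p^{\Q}$ that contains $j$ of the roots of $h$, where $1\le j\le n$. The value group at $\xi$ is $p^{\Q}\times\varrho^{\Z}$, and $|h(\xi)|\in p^{\Q}\varrho^j$. Since $N\nmid j$, the function $h$ is not an $N$-th power in the completed residue field at $\xi$. So $\xi$ has one preimage. The points with one preimage form a closed set, being the image of the fixed locus of $\mu_N$. As the type $3$ points are dense in $T$, the first assertion follows.

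Suppose that $Y^{\an}$ contains a circle. Then the topological cohomology group $H^1(Y^{\an},\F_N)$ is non-zero, so the $N$-group $\mu_N$ fixes a non-zero class in it. This class defines a connected topological covering of $Y^{\an}$, Galois of degree $N$, which by GAGA comes from an \'etale cover of curves $Y'\to Y$. Since the class is invariant, $Y'\to\PP^1$ is Galois. Its group $H$ has order $N^2$ and is thus abelian.

Let $H_\xi\subset H$ be the common stabilizer of the points above $\xi$. Every $\xi\in T$ has $N$ preimages in $(Y')^{\an}$, so $|H_\xi|=N$. For each subgroup $H'\subset H$ of order $N$ the set $\{\xi\in T: H_\xi=H'\}$ is closed, and these finitely many sets partition the connected space $T$. Hence $H_\xi=H'$ for one $H'$ and all $\xi\in T$. All the branch points lie in $T$. So $Y'/H'\to\PP^1$ is a connected unramified cover of degree $N$, which is impossible.
\end{proof}

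\subsection{Rational representations of pro-$2$ groups}
We need two known results. The first is a theorem of Roquette \cite{Ro}: the endomorphism algebra of an irreducible rational representation of a finite $2$-group is commutative unless the complex constituents of the representation are symplectic. The second is a theorem of Jaikin-Zapirain \cite[Appendix B]{Er}: for a Golod--Shafarevich group there is $\beta>0$ such that, for infinitely many $m$, the group has at least $2^{m^\beta}$ open subgroups of index $m$.

\begin{lemma}\label{lem:reps}
Let $\Delta$ be a Golod--Shafarevich group.
\begin{enumerate}
\item \label{itm:comm} There are irreducible rational representations $R$ of $\Delta$ of arbitrarily large dimension for which $\End_\Delta(R)$ is commutative.
\item \label{itm:many} There is $\beta'>0$ such that, for infinitely many $m$, the group $\Delta$ has at least $\exp(m^{\beta'})$ irreducible rational representations of dimension at most $m$.
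\end{enumerate}
\end{lemma}

\begin{proof}
For a finite group $G$ the Frobenius--Schur formula reads
$$\sum_{\chi\text{ orthogonal}}\chi(1)-\sum_{\chi\text{ symplectic}}\chi(1)=|\{g\in G: g^2=1\}|>0.$$
If $\Delta$ had only finitely many irreducible characters that are not symplectic, it would therefore have finitely many irreducible characters in all, and would be finite. So by Roquette's theorem infinitely many $R$ have a commutative endomorphism algebra. Since $\Delta$ is finitely generated and finite subgroups of $\GL_d(\Q)$ have bounded order, only finitely many of them have a given dimension $d$. This proves (\ref{itm:comm}).

Let $m=2^k$ be as in Jaikin-Zapirain's theorem. Among the open subgroups of index less than $m$, choose $H$ with the largest number $2^\delta$ of characters $H\to\{\pm1\}$. Every subgroup of index $m$ is reached from $\Delta$ in $k$ steps of index $2$, so $k\delta\ge m^\beta$. For each character $\varepsilon:H\to\{\pm1\}$ choose an irreducible rational constituent of the induced representation of $\Delta$. It has dimension less than $m$ and its restriction to $H$ contains $\varepsilon$. So each representation is chosen fewer than $m$ times, and we obtain at least $2^\delta/m$ of them. This proves (\ref{itm:many}).
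\end{proof}

\section{The tower}\label{sec:tower}
This section is devoted to the following statement.

\begin{proposition}\label{prop:tower}
There are a Golod--Shafarevich group $\Delta$, a finite quotient $G_0$, and a compatible system of Galois covers of curves $X_G\to\PP^1$ over $\Q$, indexed by the finite quotients $G$ of $\Delta$ that dominate $G_0$, such that:
\begin{enumerate}
\item \label{itm:branch} $X_G\to\PP^1$ has group $G$, is unramified outside $B$, has ramification index $2$ over each point of $B$, and has a rational point above $\infty$;
\item \label{itm:almost} $X_G\to X_{G_0}$ is \'etale, and almost trivial at every prime;
\item \label{itm:discs} if $D$ is an open disc in the line over $\C_2$ that is disjoint from the convex hull of $B\cup\{\infty\}$, then its preimage in $X_G^{\an}$ is a disjoint union of open discs.
\end{enumerate}
\end{proposition}

Fix an embedding $\Qbar\subset\C_p$ for each $p$. Let $\Pi$ be the maximal pro-$2$ quotient of $\pi_1(\PP^1_{\Qbar}\setminus B,\infty)$. It is free of rank $2r-1$, and it does not change when $\Qbar$ is replaced by $\C_p$.

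\subsection{Patching at the prime $2$}\label{sec:patch}
We work over $\C_2$. For $1\le i\le r$ let $D_i$ be the closed disc $|x-i|\le|r|$, and let $\xi_i$ be its boundary point. These discs are disjoint, because $r$ is a power of $2$. Let $\Omega$ be the affinoid defined by $|x-i|\ge|r|$ for all $i$. Let $C_i$ be the double cover
$$w^2=u_i,\qquad u_i=\frac{x-i-8r}{x-i}=1-\frac{8r}{x-i}.$$
Its branch points $i$ and $i+8r$ lie in $D_i\setminus\Omega$. On $\Omega$ we have $|u_i-1|\le|8|<|4|$. The binomial series for $\sqrt{u_i}$ therefore converges there, and trivializes $C_i$ over $\Omega$.

Let $\Xi$ be the pro-$2$ group $\langle g_1,\ldots,g_r\mid g_1^2,\ldots,g_r^2\rangle$, and let $G$ be a finite quotient of $\Xi$ that dominates $\Xi/\Phi(\Xi)$. Over $\Omega$ take the trivial cover $G\times\Omega$. Over $D_i$ take the cover $(G\times C_i|_{D_i})/\langle g_i\rangle$, where $g_i$ acts on $G$ by right multiplication and on $C_i$ by $w\mapsto-w$. Glue these along $D_i\cap\Omega$ using the trivializations. By rigid GAGA the result is an algebraic $G$-cover of the line; see \cite[Section 8.4]{Se2} for this construction. It is connected because the $g_i$ generate $G$. It is branched exactly over $B$, with inertia groups conjugate to the $\langle g_i\rangle$.

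With the base points $(1,\infty)$ these covers are compatible as $G$ varies. So they define an epimorphism $\psi:\Pi\to\Xi$.

\subsection{The relations}
We impose two kinds of relations on $\Xi$.

The group $\Gal(\Qbar/\Q)$ acts on $\Pi$ through the rational base point $\infty$. Let $\mathcal G$ be its image in $\Aut(\Pi)$. The dual of $\Pi/\Phi(\Pi)$ is spanned by the Kummer classes of the functions $(x-b)/(x-b')$ with $b,b'\in B$, and these are defined over $\Q$. So $\mathcal G$ acts trivially on $\Pi/\Phi(\Pi)$, and is a pro-$2$ group. For $p>9r$ the points of $B\cup\{\infty\}$ are distinct modulo $p$, and the action is unramified at $p$ by Grothendieck's specialization theorem \cite[Expos\'e XIII]{SGA}. Hence $\mathcal G/\Phi(\mathcal G)$ is a quotient of the Galois group of $\Q(\sqrt{-1},\sqrt p: p\le 9r)$. It follows that $\mathcal G$ has generators $\sigma_0,\ldots,\sigma_s$. Choose generators $\pi_1,\ldots,\pi_{2r-1}$ of $\Pi$. The relators of the first kind are
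\begin{equation}\label{eqn:rel1}
\psi\bigl(\sigma_j(\pi_k)\pi_k^{-1}\bigr),\qquad 0\le j\le s,\quad 1\le k\le 2r-1.
\end{equation}

Now let $p$ be odd. The convex hull of $B$ in the line over $\C_p$ is a tree with $2r$ leaves. Let $V_p$ be its set of vertices of valence at least $3$. The components of the complement of $V_p$ are open discs containing at most one point of $B$, and at most $2r-3$ open annuli containing none. If $p>9r$ then $V_p$ consists of the Gauss point and there are no annuli. By fact (c) of Section \ref{sec:facts}, the fundamental group of each annulus $\mathcal A$ has procyclic image in $\Pi$. Choose a generator $\gamma_{\mathcal A}$ of this image, which is defined up to conjugacy. The relators of the second kind are
\begin{equation}\label{eqn:rel2}
\psi(\gamma_{\mathcal A})^2,
\end{equation}
for all of these annuli and all odd $p$.

Let $\Delta$ be the quotient of $\Xi$ by the closed normal subgroup generated by (\ref{eqn:rel1}) and (\ref{eqn:rel2}), and let $q:\Pi\to\Delta$ be the induced map. All these relators lie in $\Phi(\Xi)$. The resulting presentation of $\Delta$ has $r$ generators, and by (\ref{eqn:r}) its number of relators is at most
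$$r+(s+1)(2r-1)+(s-1)(2r-3)\le 5rs<r^2/4.$$
So $\Delta$ is a Golod--Shafarevich group. Let $G_0$ be a finite quotient of $\Delta$ that dominates $\Delta/\Phi(\Delta)=\Xi/\Phi(\Xi)$, and into which each of the finitely many finite groups $\langle q(\gamma_{\mathcal A})\rangle$ injects.

\subsection{The covers}
\begin{proof}[Proof of Proposition \ref{prop:tower}]
By (\ref{eqn:rel1}) the homomorphisms $q\circ\sigma_j$ and $q$ agree on generators of $\Pi$. Hence $q\circ\sigma=q$ for all $\sigma\in\mathcal G$. So $q$ extends to a homomorphism
$$\pi_1(\PP^1_{\Q}\setminus B,\infty)=\pi_1(\PP^1_{\Qbar}\setminus B,\infty)\rtimes\Gal(\Qbar/\Q)\longrightarrow\Delta$$
that is trivial on the second factor. A finite quotient $G$ of $\Delta$ dominating $G_0$ thus gives a geometrically connected $G$-cover $X_G$ over $\Q$ in which $\infty$ splits completely. Over $\C_2$ it is the cover of Section \ref{sec:patch}. This proves (\ref{itm:branch}). Since the ramification indices of $X_G$ and $X_{G_0}$ agree, $X_G\to X_{G_0}$ is \'etale.

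Let $p$ be odd, and let $O$ be a component of the complement of $V_p$. By fact (c), the stabilizer in $G$ of a component above $O$ is trivial, or an inertia group, or conjugate to the image of some $\langle\gamma_{\mathcal A}\rangle$. In each case it injects into $G_0$. So every component of $X_G^{\an}$ above $O$ maps isomorphically onto its image in $X_{G_0}^{\an}$. This is (\ref{itm:almost}) at $p$.

Let $p=2$. A connected set that avoids $\xi_1,\ldots,\xi_r$ lies in $\Omega$ or in one of the $D_i$. Above $\Omega$, both $X_G$ and $X_{G_0}$ are disjoint unions of copies of $\Omega$. Above $D_i$, both are disjoint unions of copies of $C_i|_{D_i}$. In each case the copies in $X_G$ map isomorphically to the copies in $X_{G_0}$. This is (\ref{itm:almost}) at $2$.

Finally, $\xi_i$ lies on the path from $i$ to $\infty$. So a disc $D$ as in (\ref{itm:discs}) lies in $\Omega$ or in some $D_i$. In the first case $X_G$ is trivial over $D$. In the second case its preimage is a union of copies of $C_i|_D$. In the coordinate $u_i$ the set $D$ is an open disc in the affine line, and its preimage under the polynomial $w\mapsto w^2$ consists of one or two open discs.
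\end{proof}

From now on $G$ denotes a finite quotient of $\Delta$ that dominates $G_0$.

\section{Good reduction}\label{sec:good}
In this section $t\in\Q\setminus B_0$ is arbitrary.

\subsection{The toric part vanishes}
\begin{proposition}\label{prop:potgood}
The variety $P_{G,t}$ has potentially good reduction at every prime $p$.
\end{proposition}

\begin{proof}
We work over $\C_p$ and write $X,Y,Z$ for $X_G,Y_t,Z_{G,t}$. Let $T$ be the convex hull of $B_0\cup\{t,\infty\}$. The cover $Z\to\PP^1$ is Galois with group $G\times\mu_N$. By Lemma \ref{lem:tree}, the stabilizer of a point of $Z^{\an}$ above $T$ surjects onto $\mu_N$. Since $|G|$ is prime to $N$, it contains $\mu_N$. Thus $\mu_N$ fixes the preimage of $T$ pointwise.

We claim that every embedded circle in $Z^{\an}$ lies above $T$. A component $D$ of the complement of $T$ is an open disc without branch points, whose boundary is a single point $\xi\in T$. Let $E$ be a component of its preimage in $Z^{\an}$, and suppose that a circle $\mathcal S$ meets $E$.

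Assume first that $p$ is odd. Then $X$ is trivial over $D$ by fact (c), so $E$ maps isomorphically onto its image in $Y^{\an}$. If $\mathcal S\subset E$, the image of $\mathcal S$ is a circle in $Y^{\an}$. Otherwise $\mathcal S\cap E$ contains an open arc whose endpoints lie above $\xi$. The arc maps injectively to $Y^{\an}$, and both endpoints go to the unique point of $Y^{\an}$ above $\xi$. So we again find a circle in $Y^{\an}$. Both cases contradict Lemma \ref{lem:tree}.

Assume now that $p=2$. Then $Y$ is trivial over $D$, so $E$ maps isomorphically onto its image in $X^{\an}$. By Proposition \ref{prop:tower}(\ref{itm:discs}), $E$ is an open disc. Choose a closed subdisc of $E$ whose interior meets $\mathcal S$. Its boundary in $Z^{\an}$ is one point, and a circle stays connected when a point is removed. So $\mathcal S$ lies in this closed disc. But a disc contains no circle. The claim is proved.

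By fact (b), the group $H_1(Z^{\an},\Z)$ is generated by embedded circles. So $\mu_N$ acts trivially on it, and hence on the toric part of the reduction of $\Jac(Z)$. The toric part for the isogeny factor $P_{G,t}$ is then fixed by $\mu_N$ and killed by the sum of the elements of $\mu_N$. It is a torus killed by $N$, so it is trivial.
\end{proof}

\subsection{One field suffices}
\begin{proposition}\label{prop:good}
Let $K$ be a number field over which $\Jac(Z_{G_0,t})$ is semistable. Then every $P_{G,t}$ has good reduction at every prime of $K$.
\end{proposition}

\begin{proof}
The cover $Z_{G,t}\to Z_{G_0,t}$ is the pullback of $X_G\to X_{G_0}$. By Proposition \ref{prop:tower}(\ref{itm:almost}) it is \'etale, Galois, and almost trivial at every prime. Both curves dominate $Y_t$, so they have genus at least $2$. The map $Z_{G,t}\to X_G$ is totally ramified at a rational point of $X_G$ above $\infty$, and so $Z_{G,t}$ has a rational point.

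By Lemma \ref{lem:semistable}, $\Jac(Z_{G,t})$ is semistable at every prime of $K$. The same then holds for $P_{G,t}$. A semistable abelian variety with potentially good reduction has good reduction, so Proposition \ref{prop:potgood} completes the proof.
\end{proof}

\section{Concerning endomorphisms}\label{sec:end}
We now let $t$ vary in $U=\mathbf A^1_{\Q}\setminus B_0$. The divisor of $(x-t)\prod_{b\in B_0}(x-b)$ on $X_G\times U$ has support finite \'etale over $U$, and its multiplicities are prime to $N$. So the $Z_{G,t}$ form a smooth projective family over $U$. For a module over $\Z[1/N][\mu_N]$, we call the direct summand killed by the sum of the elements of $\mu_N$ its {\it new part}. With coefficients in a field of characteristic zero, $H^1(P_{G,t})$ is the new part of $H^1(Z_{G,t})$.

Let $Z^\circ_{G,t}$ and $Y_t^\circ$ be the affine curves obtained by removing the points above $B_0\cup\{t,\infty\}$. These points are fixed by $\mu_N$, so removing them does not change the new part of $H^1$.

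\subsection{The monodromy matrices}
Let $\Gamma=\pi_1(\C\setminus B_0,t)$. The group $F=\pi_1(\C\setminus(B_0\cup\{t\}))$ is free on a standard system of loops $z,x_0,x_1,\ldots,x_{2r}$, whose product is a loop around all the punctures. We choose them so that $z$ encircles $t$ and $x_0$ encircles $0$.

Let $\rho$ be an irreducible complex representation of $G$ on a space $M$, regarded as a representation of $F$. Let $\zeta\ne1$ be an $N$-th root of unity. We make $M$ an $F$-module by letting $z$ act as $\zeta$ and $x_i$ as $A_i=\zeta\rho(x_i)$, and we put $V(\rho,\zeta)=H^1(F,M)$. By Proposition \ref{prop:tower}(\ref{itm:branch}),
\begin{equation}\label{eqn:A}
A_0=\zeta,\qquad A_i^2=\zeta^2,\qquad A_0A_1\cdots A_{2r}=\zeta^{2r+1}.
\end{equation}
In particular all the operators $A_i-1$ and $\zeta A_i-1$ are invertible. Decomposing the regular representation of $G\times\mu_N$ gives
\begin{equation}\label{eqn:decomp}
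H^1(P_{G,t}(\C),\C)=\bigoplus_{\rho}\bigoplus_{\zeta\ne1}V(\rho,\zeta)^{\oplus\dim\rho}.
\end{equation}

To compute the action of $\Gamma$, let $t$ move in a large disc and take the base point of $F$ outside that disc. The fibres of $Z_{G,t}$ over the base point then form a trivial family. So (\ref{eqn:decomp}) is a decomposition of $\Gamma$-modules, and $\Gamma$ acts through the pure braid automorphisms of $F$. These are \cite[Corollary 1.8.3]{Bi}, for $0\le j\le 2r$,
$$z\mapsto(zx_j)z(zx_j)^{-1},\qquad
x_i\mapsto\begin{cases}\kappa_jx_i\kappa_j^{-1}& i<j,\\ zx_jz^{-1}& i=j,\\ x_i& i>j,\end{cases}$$
where $\kappa_j=zx_jz^{-1}x_j^{-1}$.

Each class in $H^1(F,M)$ contains exactly one cocycle $c$ with $c(z)=0$. Setting $v_i=c(x_i)$ identifies $V(\rho,\zeta)$ with $M^{2r+1}$. Let $c'$ be the composition of $c$ with the $j$-th automorphism. As $c(\kappa_j)=(\zeta-1)v_j$, we have $c'(z)=(1-\zeta)\zeta v_j$, and $c'(x_i)$ equals
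$$v_i+(1-A_i)(\zeta-1)v_j,\qquad \zeta v_j,\qquad v_i$$
in the three cases $i<j$, $i=j$, $i>j$. Subtract the coboundary $g\mapsto(1-g)\zeta v_j$. We find that $\Gamma$ has generators $\tau_0,\ldots,\tau_{2r}$ acting by
\begin{equation}\label{eqn:T}
\tau_j v=v+\iota_j(v_j),\qquad
\iota_j(u)_i=\begin{cases}(A_i-1)u& i<j,\\ (\zeta A_j-1)u& i=j,\\ \zeta(A_i-1)u& i>j.\end{cases}
\end{equation}
If $u\ne0$ then every coordinate of $\iota_j(u)$ is non-zero.

\subsection{Irreducibility}
The following lemma is a special case of the basic properties of middle convolution \cite{Ka,DR}. We include the short proof.

\begin{lemma}\label{lem:irred}
The $\Gamma$-modules $V(\rho,\zeta)$ are irreducible and pairwise non-isomorphic.
\end{lemma}

\begin{proof}
We first check that $V=V(\rho,\zeta)$ is the direct sum of the subspaces $\iota_j(M)$. Suppose that $\sum_j\iota_j(u_j)=0$, and put
$$w_i=\zeta\sum_{j<i}u_j+\sum_{j\ge i}u_j,\qquad 0\le i\le 2r+1.$$
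The $i$-th coordinate of the relation says that $w_i=A_iw_{i+1}$. As $w_{2r+1}=\zeta w_0$, equation (\ref{eqn:A}) gives $w_0=\zeta^{2r+2}w_0$. Since $2r+2<N$ we get $w_0=0$. So all the $w_i$ vanish, and so does $(\zeta-1)u_i=w_{i+1}-w_i$. A count of dimensions finishes the check.

For $j\ge1$ and $u\in M$ formula (\ref{eqn:T}) gives
\begin{equation}\label{eqn:recover}
\begin{aligned}
(\tau_j-1)\iota_0(u)&=\iota_j\bigl(\zeta(A_j-1)u\bigr),\\
(\tau_0-1)(\tau_j-1)\iota_0(u)&=\iota_0\bigl(\zeta(\zeta-1)(A_j-1)u\bigr).
\end{aligned}
\end{equation}
Let $W\subset V$ be a non-zero submodule. Take $v\in W$ with some $v_j\neq0$. Then $(\tau_0-1)(\tau_j-1)v$ is a non-zero element of $W\cap\iota_0(M)$. By the second line of (\ref{eqn:recover}), the space $\iota_0^{-1}(W)$ is invariant under all the $A_j$, so it equals $M$. By the first line, $W$ contains every $\iota_j(M)$. Hence $W=V$.

The eigenvalues of $\tau_0$ are $1$ and $\zeta^2$, and they determine $\zeta$ because $N$ is odd. The image of $\tau_0-1$ is $\iota_0(M)$, and (\ref{eqn:recover}) recovers the operators $A_j$ on it. So the module $V$ determines $\rho$ as well.
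\end{proof}

\subsection{Subgroups of finite index}
Here we use the auxiliary branch point $0$ again. Because $A_0$ is a scalar, the problem reduces to representations of dimension two.

\begin{proposition}\label{prop:strong}
Let $\Gamma'\subset\Gamma$ have finite index. The $V(\rho,\zeta)$ are irreducible and pairwise non-isomorphic as $\Gamma'$-modules.
\end{proposition}

\begin{proof}
We may assume that $\Gamma'$ is normal. We will use the following consequence of Schur's lemma: two representations of a group that are irreducible and isomorphic on a normal subgroup differ by a twist by a character.

Fix $V=V(\rho,\zeta)$ and $j\ge1$. Put $\Gamma_j=\langle\tau_0,\tau_j\rangle$ and $\Gamma_j'=\Gamma_j\cap\Gamma'$. Let $u$ be an eigenvector of $A_j$, with eigenvalue $a=\pm\zeta$. The vectors $e=\iota_0(u)$ and $e'=\iota_j(u)$ span a $\Gamma_j$-invariant plane, on which
$$\tau_0e=\zeta^2e,\quad \tau_0e'=e'+(\zeta-1)e,\quad \tau_je=e+\zeta(a-1)e',\quad \tau_je'=\zeta ae'.$$
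Call this module $L_a$. The map $v\mapsto(v_0,v_j)$ sends it to $\C u\oplus\C u$, with determinant
$$\det\begin{pmatrix}\zeta^2-1&\zeta-1\\ \zeta(a-1)&\zeta a-1\end{pmatrix}=(\zeta-1)(\zeta^2a-1)\ne0.$$
Let $u$ run through an eigenbasis of $A_j$. We see that $V$ is the direct sum of copies of $L_\zeta$ and $L_{-\zeta}$ and of the subspace $v_0=v_j=0$, on which $\Gamma_j$ acts trivially.

The eigenlines of $\tau_0$ on $L_a$ are $\C e$ and $\{v_0=0\}$. Those of $\tau_j$ are $\C e'$ and $\{v_j=0\}$. These four lines are distinct, since the determinant and all entries of the matrix above are non-zero. In $\PGL(L_a)$ the element $\tau_0$ has order $N$, while $\tau_j$ has order $N$ if $a=\zeta$ and order $2N$ if $a=-\zeta$. A proper algebraic subgroup of $\PGL_2(\C)$ fixes a point of the projective line, or preserves a pair of points, or is isomorphic to $A_4$, $S_4$ or $A_5$. An element that interchanges two points has order $2$. As $N\ge7$ and there is no common eigenline, none of these cases occurs. Thus $\Gamma_j$ is Zariski dense in $\PGL(L_a)$, and so is $\Gamma_j'$.

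It follows that $L_\zeta$ and $L_{-\zeta}$ are irreducible under $\Gamma'_j$. They are not isomorphic under $\Gamma'_j$, since twisting by a character does not change the projective order of $\tau_j$. Therefore $\End_{\Gamma_j'}(V)=\End_{\Gamma_j}(V)$. This holds for all $j\ge1$, and so
$$\End_{\Gamma'}(V)=\End_\Gamma(V)=\C$$
by Lemma \ref{lem:irred}. By Clifford's theorem $V$ is semisimple under $\Gamma'$. Hence it is irreducible.

Finally suppose that $V$ and $V'=V(\rho',\zeta')$ are isomorphic under $\Gamma'$. Then $V'\cong V\otimes\varepsilon$ for a character $\varepsilon$ of $\Gamma$. By (\ref{eqn:T}), on both $V$ and $V'$ the fixed space of $\tau_j$ has more than half the dimension of the whole space. This forces $\varepsilon(\tau_j)=1$ for every $j$. So $V\cong V'$ under $\Gamma$, and Lemma \ref{lem:irred} applies.
\end{proof}

\subsection{One specialization for the whole tower}
Let $\mathcal H_G$ be the new part of the geometric \'etale cohomology $H^1(Z_{G,t},\Z_2)$. It is a representation of the \'etale fundamental group $\pi_1(U)$ that commutes with the action of $G$. Let $\Lambda$ be the image of $\pi_1(U)$ in $\prod_G\GL(\mathcal H_G)$. A point $t\in U(\Q)$ gives a homomorphism $\Gal(\Qbar/\Q)\to\Lambda$, defined up to conjugacy.

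\begin{lemma}\label{lem:hilbert}
For infinitely many $t\in U(\Q)$ the homomorphism $\Gal(\Qbar/\Q)\to\Lambda$ is surjective.
\end{lemma}

\begin{proof}
We first show that $\Lambda$ has an open normal pro-$2$ subgroup. Over an algebraically closed field, the \'etale $G$-cover $Z^\circ_{G,t}\to Y^\circ_t$ gives an exact sequence
$$0\to H^1(G,\F_2)\to H^1(Y_t^\circ,\F_2)\to H^1(Z^\circ_{G,t},\F_2)^G\to H^2(G,\F_2).$$
The group $\mu_N$ acts trivially on the outer terms. Taking new parts, we see that pullback identifies $H^1(Y_t,\F_2)$ with $(\mathcal H_G/2)^G$.

Let $\Lambda_0\subset\Lambda$ be the kernel of the action on $H^1(Y_t,\F_2)$. It is open and normal. For $\lambda\in\Lambda_0$, the operator $\lambda-1$ is a $G$-endomorphism of $\mathcal H_G/2$ that kills the $G$-invariants. If it were not nilpotent, it would be bijective on a non-zero $G$-submodule. But every such submodule has non-zero invariants, because $G$ is a $2$-group. So $\lambda$ is unipotent on $\mathcal H_G/2$ for every $G$, and $\Lambda_0$ is a pro-$2$ group.

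Next, $\Lambda$ is generated by the image of the geometric fundamental group, which is finitely generated, and by the image of $\Gal(\Qbar/\Q)$ at any one point $t_0\in U(\Q)$. By Proposition \ref{prop:good}, the latter image is the Galois group of an extension unramified outside a finite set of primes. It has an open pro-$2$ subgroup. This subgroup is finitely generated, since a number field has only finitely many quadratic extensions unramified outside a given finite set. Hence $\Lambda$ and $\Lambda_0$ are finitely generated, and $\Phi(\Lambda_0)$ is open in $\Lambda$.

By Hilbert's irreducibility theorem there are infinitely many $t\in U(\Q)$ for which the Galois image $H$ surjects onto the finite group $\Lambda/\Phi(\Lambda_0)$. For such $t$ we have $(H\cap\Lambda_0)\Phi(\Lambda_0)=\Lambda_0$. So $H\supset\Lambda_0$, and $H=\Lambda$.
\end{proof}

\subsection{Conclusion of the proof}
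\begin{proof}[Proof of Theorem \ref{thm:Main}]
Take the tower of Proposition \ref{prop:tower}, and take $t$ as in Lemma \ref{lem:hilbert}. Assertion (\ref{itm:good}) is Proposition \ref{prop:good}.

Since $\dim V(\rho,\zeta)=(2r+1)\dim\rho$, the decomposition (\ref{eqn:decomp}) shows that $H_1(P_{G,t}(\C),\Q)$ is free of rank $2r+1$ over $\Q[G]\otimes\Q(\zeta_N)$. In particular this algebra embeds in $\End^0(P_{G,t})$.

All endomorphisms of $P_{G,t}$ are defined over some number field. By the choice of $t$, their action on $\mathcal H_G\otimes\Q_2$ commutes with an open subgroup of $\Lambda$. By comparison with singular cohomology, they commute with a subgroup $\Gamma'\subset\Gamma$ of finite index. Now (\ref{eqn:decomp}) and Proposition \ref{prop:strong} give
$$\dim_{\Q}\End^0(P_{G,t})\le\sum_\rho\sum_{\zeta\ne1}(\dim\rho)^2=(N-1)|G|.$$
The right hand side is the dimension of $\Q[G]\otimes\Q(\zeta_N)$. This proves (\ref{itm:end}).
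\end{proof}

\section{Final remarks and questions}

\begin{remark}
The condition on $K$ in Theorem \ref{thm:Main} concerns only its completions at the bad primes of one curve. Even so, the fields that we obtain are enormous. We have not tried to optimize (\ref{eqn:r}), and $N$ must exceed $2r+2$.
\end{remark}

\subsection{Small fields}
Brumer and Kramer also ask whether there are only finitely many Schoof pairs. We do not settle this. A first test is the following.

\begin{question}
Is $(\Q,S)$ a Schoof pair for every finite set $S$? Is $(K,\emptyset)$ a Schoof pair for every quadratic field $K$?
\end{question}

Our varieties are defined over $\Q$ but are not semistable there, by the theorem of Fontaine and Abrashkin. Inertia acts on their Tate modules through finite groups, and the only role of $K$ is to make these actions trivial.

\subsection{Curves}
The curves $Z_{G,t}$ have bad reduction. It is only their Prym varieties that are good everywhere.

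\begin{question}
Is there a number field over whose ring of integers there are smooth proper curves of arbitrarily large genus?
\end{question}

\subsection{Endomorphisms}
The action of $\mu_N$ is what removes the toric parts, so all of our examples have $\Q(\zeta_N)$ in their endomorphism algebra.

\begin{question}
Does Theorem \ref{thm:intro} remain true if one requires $\End^0(A_i)=\Q$?
\end{question}

\end{document}
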